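\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\poly}{poly}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\wt}{\widetilde}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\title{Sum-of-Squares Optimization below the $U^{2.5}$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

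\begin{document}
\maketitle

\begin{abstract}
Let $U=\binom{n+2d}{2d}$ be the dimension of the space of $n$-variate polynomials of degree at most $2d$. We give a randomized interior-point method that optimizes over the sum-of-squares (SOS) cone to accuracy $\delta$ in time $U^{2.5-c}\log^{O(1)}(1/\delta)$, for all $n$ and $d$ and a small absolute constant $c>0$. With current matrix multiplication, the best worst-case exponent in the literature is $2.75$. The exponent $2.5$ is the cost of reading the input once in each of $\sqrt U$ iterations. Our bound holds for all semidefinite programs with low-rank or sparse constraints of total size $U$. In particular, the Max-Cut relaxation on $N$ vertices can be solved to high accuracy in time $N^{2.5-c}$.

The algorithm takes long steps and computes each of them inside sketches of dimension about $\sqrt U$. To make these sketches accurate we introduce a barrier that combines matrix Lewis weights with the matrix Dyson equation.
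\end{abstract}

\section{Introduction}

Writing a polynomial as a sum of squares is the standard tractable way to certify that it is nonnegative. Searching for such certificates is the computational core of polynomial optimization and of the Lasserre hierarchy. Let $\Sigma_{n,2d}$ be the cone of $n$-variate SOS polynomials of degree at most $2d$, and put $L=\binom{n+d}{d}$ and $U=\binom{n+2d}{2d}$. \emph{SOS optimization} is the problem
\begin{equation}\label{eq:sos}\tag{SOS}
\min\{\pr{c}{x} : Ax=b,\ x\in\Sigma_{n,2d}\},\qquad A\in\R^{m\times U},\quad m\le U .
\end{equation}
The input consists of up to $U^2$ numbers. We consider algorithms whose running time is polylogarithmic in the accuracy.

\paragraph{Earlier SOS solvers.}
Papp and Y\i ld\i z \cite{py19} showed that in an interpolant basis an iteration of an interior-point method (IPM) costs $U^\omega$, for a total of $L^{1/2}U^\omega$. Jiang, Natura and Weinstein \cite{jnw22} maintained the inverse Hessian under low-rank updates and obtained $L^{1/2}U^2+LU^{\omega-1/2}$. It is now known that $\omega\le 9/4$ \cite{ope26}. Measured by $U$, the hardest instances are those of high degree, where $U=L^{1+o(1)}$, and there both bounds equal $U^{2.75}$. General solvers for semidefinite programs (SDPs) \cite{jklps20,hjstz22,sz26b} are slower on these instances.

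Better inverse maintenance alone cannot bring this exponent below $2.5$. These methods take about $\sqrt U$ iterations, and in each of them a single matrix--vector product already costs $U^2$. For linear programs this obstacle was removed in \cite{cls19} by sampling coordinates of the slack vector. That option is missing here, since the directions in which a slack \emph{matrix} approaches the boundary are dense and are not known in advance. Song and Zhang \cite{sz26b} recently passed the corresponding barrier for dense SDPs, whose input has cubic size. Their iterations still cost more than the size of the slack matrix.

Our main result passes the barrier at $2.5$.

\begin{theorem}[Main result, informal version of Theorem~\ref{thm:main}]\label{thm:informal}
There is an absolute constant $c>0$ and a randomized algorithm that solves \eqref{eq:sos} to accuracy $\delta$ in time $U^{2.5-c}\log^{O(1)}(1/\delta)$.

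The same bound holds, given a strictly feasible primal--dual pair, for every SDP whose dimension is at most $U$ and whose constraint matrices have total rank at most $U$, or at most $U$ nonzero entries in total.
\end{theorem}

The second statement covers the Max-Cut relaxation and the Lov\'asz theta function of sparse graphs, for which the best exponent we know of in the literature is also $\omega+1/2$. The constant $c$ that our proof gives is tiny, and we do not compute it. We do not reach the natural target $U^\omega$. The theorem relies on the recent matrix multiplication bounds in Fact~\ref{fac:mm}.

\paragraph{Our techniques.}
After the usual normalization, the constraint matrices form a $3$-tensor with $U^3$ entries but squared Frobenius norm only $U$. Suppose we contract this tensor with two vectors, each replaced by an independent Gaussian sketch of dimension $s$. The two sketching errors together contribute a squared error of $U/s^2$. Hence $s$ slightly above $\sqrt U$ suffices, \emph{provided that no slice of the tensor is heavy}. If vectors are kept in implicit form, a contraction then costs about $U^{3/2}$. One rectangular matrix product, of cost about $U^2$, prepares enough sketches to run a whole gradient descent. We use this descent to take a step that is polynomially longer than a Newton step.

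The logarithmic barrier does not prevent heavy slices. For example, if the constraints contain an entire row of the matrix, then one direction carries all the leverage. We therefore design a barrier whose gradient is a weight matrix $W\succeq I$ with the following property. In a basis $A_1,\dots,A_m$ that is orthonormal for the weighted metric,
\begin{equation}\label{eq:intro}
\sum_i A_i^2\preceq O(1)\cdot I\qquad\text{and}\qquad \sum_i A_iWA_i\preceq O(1)\cdot W .
\end{equation}
The first inequality is the familiar property of Lewis weights. The second has no counterpart in linear programming, where it follows from the first. It says that a direction coupled to heavy directions is itself heavy. We obtain it by evaluating the Lewis potential at the solution of a matrix Dyson equation instead of at the slack.

The inequalities \eqref{eq:intro} also remove the main loss in \cite{jnw22}, where a rank-$r$ change of the slack causes a rank-$Lr$ change of the Hessian. Under our barrier, a move that changes the potential by $r$ affects only $\Ot(r)$ directions of the Hessian.

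\paragraph{Borrowed ideas.}
The Lewis potential is due to Lee and Sidford \cite{ls19}. Its matrix form, and its analysis along exponential curves, appear in Song and Zhang \cite{sz26a}. The Dyson constraint is the one in Lehner's formula \cite{leh99}. Epochs in which few eigenvalues of the slack change are used in \cite{sz26b}. Lemma~\ref{lem:path} is an oracle version of the path-following scheme of Dvurechensky and Nesterov \cite{dn24}. Sketched tensor contractions go back to \cite{wtsa15}, sketches prepared in advance for an IPM to \cite{lsz19}, and deflation before random probing to \cite{mmmw21}.

\section{Preliminaries}

We write $|v|$ for the Euclidean norm and $|v|_M^2=v^\top Mv$. For matrices, $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_{2p}$ are the spectral, Frobenius and Schatten norms, and $\circ$ is the Hadamard product. For symmetric $B$ and $W\succeq0$ we put $\|B\|_W^2=\tr WB^2$. Scalar functions act on symmetric matrices through their eigenvalues. The \emph{gap} of a point $z$ for a function $f$ is $f(z)-\min f$.

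\paragraph{Parameters.}
Let $\ell=\log(U/\delta)$. The notation $\Ot$ hides powers of $\ell$. For a small absolute constant $\gamma>0$, fixed in Section~\ref{sec:time}, let
\[
\kappa=U^{\gamma},\qquad E_0=\kappa^2,\qquad E_1=\kappa^2\sqrt U .
\]
The exponents hidden in $\Ot$ and in $\poly(\kappa)$ do not depend on $\gamma$. We assume that $U$ is large and $\ell\le\kappa^{\gamma}$, since otherwise a classical IPM runs in time $\ell^{O(1)}$. Thus every $\Ot(1)$ factor is at most $\kappa^{1/10}$.

\paragraph{Model of computation.}
We count real arithmetic operations and Gaussian samples. Eigendecompositions take matrix multiplication time \cite{bgks20}. We run them, and all geometrically convergent iterations, to precision $\exp(-\poly(\ell))$ and treat the results as exact. All matrices that we invert have condition number $e^{O(\ell)}$.

An estimate that has error at most $\epsilon$ with probability $9/10$ is made reliable by repeating it $O(\log U)$ times and choosing a result within $2\epsilon$ of a majority. In this way every randomized subroutine below fails with probability at most $U^{-10}$.

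\begin{fact}[Matrix multiplication \cite{ope26,uzn26}]\label{fac:mm}
For fixed $k\ge1/2$, the product of a $U\times U^k$ and a $U^k\times U$ matrix takes time $U^{1+k+1/(4k)+o(1)}$, and so does any permutation of this shape. In particular $\omega\le9/4$, and for $k=1/2+x$ the exponent is at most $2+2x^2$.
\end{fact}

\begin{fact}[Matrix inequalities]\label{fac:ineq}
Let $p\ge1$.
\begin{enumerate}
\item (Lieb--Thirring, see \cite{bha97}.) For $M,Z\succeq0$, $\tr(MZM)^p\le\tr M^{2p}Z^p$.
\item (Three-lines theorem.) For symmetric $Q,D$ and any $Z$, the function $(a,b)\mapsto\|e^{aQ}Ze^{bD}\|_{2p}$ is log-convex.
\end{enumerate}
\end{fact}

\begin{fact}[Gaussian estimates]\label{fac:gauss}
A \emph{sketch} of dimension $s$ is a matrix $\Omega$ with $s$ independent $N(0,I/s)$ columns.
\begin{enumerate}
\item $\E\,\Omega\Omega^\top=I$ and $\mathrm{Var}(\tr M\Omega\Omega^\top)\le2\|M\|_F^2/s$. Hence $\Omega\Omega^\top a$ has mean $a$ and covariance at most $(2|a|^2/s)I$.
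\item (\cite{tro12}.) If a $d_1\times d_2$ matrix $K$ depends linearly on a standard Gaussian vector, and $\|\E KK^\top\|,\|\E K^\top K\|\le\sigma^2$, then $\Pr[\|K\|\ge t]\le(d_1+d_2)e^{-t^2/2\sigma^2}$.
\end{enumerate}
\end{fact}

\begin{definition}[Passes]
A \emph{pass} is a matrix product with dimensions $O(U)$, $O(U)$ and $\sqrt U\poly(\kappa)$, in any order. A matrix is \emph{thin} if it is given as a product with inner dimension $\sqrt U\poly(\kappa)$. A matrix is \emph{accessible} if it and its transpose can be applied to $\sqrt U\poly(\kappa)$ vectors in $\Ot(1)$ passes.
\end{definition}

\begin{fact}[Randomized subspace iteration, see \cite{hmt11}]\label{fac:out}
Let $M$ be symmetric and accessible, with $\|M\|\le e^{O(\ell)}$ and at most $\sqrt U\poly(\kappa)$ eigenvalues outside $[-1/4,1/4]$. Then $\Ot(1)$ passes yield all eigenpairs with $|\lambda|>\theta$, for some $\theta\in[1/3,1/2]$.
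\end{fact}

We call these eigenpairs the \emph{outliers} of $M$, and their orthogonal complement the \emph{bulk}. Powers and the logarithm of $I+M$ are then accessible: evaluate them directly on the outliers and by Taylor series on the bulk. By scaling and symmetric dilation, the fact also gives the large singular values and vectors of a rectangular matrix.

Our local models are built from two convex functions on $(-1,\infty)$:
\[
\psi_0(x)=x-\log(1+x)\ \le\ \psi(x)=x-1+\frac1{1+x}=\frac{x^2}{1+x}.
\]
Both are quadratic near $0$ and have slope $1$ at infinity.

\begin{lemma}[Comparison]\label{lem:psi}
Let $\alpha\ge1$.
\begin{enumerate}
\item If $W\succeq0$, $B\preceq\Delta$, $\|B\|\le\alpha$ and $0<\eta\le\frac1{2\alpha}$, then $\tr W\psi(\eta\Delta)\le\eta\pr{W}{\Delta-B}+2\eta^2\|B\|_W^2$.
\item If $0<1+x\le e^{\alpha/2}$ and $b=\min(x,\alpha)$, then $\psi_0(x)\ge x-b+\frac{b^2}{4\alpha}$.
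\item For such $x,b$ and $\eta=\frac1{12\alpha}$, we have $\psi(\eta x)\le\eta\psi_0(x)-\eta^2b^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $(I+\eta\Delta)^{-1}\preceq(I+\eta B)^{-1}$, we have $\psi(\eta\Delta)\preceq\eta(\Delta-B)+\psi(\eta B)$, and $\psi(x)\le2x^2$ for $x\ge-1/2$. This is Part 1. For Part 2, use $\psi_0(x)\ge x^2/(2+2\alpha)$ if $x\le\alpha$, and $\psi_0(x)\ge x-\alpha/2$ otherwise. Part 3 combines the first two.
\end{proof}

\section{Background of sum-of-squares optimization}

In the interpolant basis of \cite{py19} there is a matrix $P\in\R^{U\times L}$ such that
\[
\Sigma_{n,2d}=\{\diag(PXP^\top):X\succeq0\},\qquad \Sigma_{n,2d}^*=\{s:P^\top\diag(s)P\succeq0\}.
\]
We use nothing else about $P$. From now on $P\in\R^{U\times L}$ and $A\in\R^{m\times U}$ are arbitrary, with $L,m\le U$. Define
\[
\Delta(y)=\sum_{i=1}^my_iA_i=P^\top\diag(A^\top y)P,\qquad \A(M)=(\tr A_iM)_{i\le m}.
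\]
This form is preserved by congruences and by linear changes of $y$. For symmetric $M,M',\Gamma$ we have
\begin{equation}\label{eq:had}
\begin{aligned}
\K_\Gamma[M]&:=\sum_{i,j}\Gamma_{ij}A_iMA_j=P^\top\big((A^\top\Gamma A)\circ(PMP^\top)\big)P,\\
(\tr MA_iM'A_j)_{i,j}&=A\big((PMP^\top)\circ(PM'P^\top)\big)A^\top ,
\end{aligned}
\end{equation}
so both take matrix multiplication time. We write $\K=\K_I$ and $\cH[M]=(\tr MA_iA_j)_{i,j}$.

Consider an SDP with constraint matrices $A_i$ and a strictly feasible primal--dual pair. After a shift of $y$ and a congruence, the initial slack is $I$. Let $C$ be the initial primal matrix in these coordinates, scaled to have norm $1$. The dual problem is then
\[
\OPT(C)=\min\{\pr{C}{S(y)}:S(y)\succeq0\},\qquad S(y)=I+\Delta(y).
\]
The primal feasible points are the $X\succeq0$ with $\A(X)=\A(C)$, and the duality gap is $\pr{X}{S(y)}$. We discard dependent constraints and make the $A_i$ orthonormal in the Frobenius inner product.

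\begin{theorem}[Main result]\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $\delta\in(0,1/2)$ and $\delta I\preceq C\preceq I$. With probability at least $1-1/U$, Algorithm~1 returns $y$ and $X\succeq0$ such that
\[
S(y)\succeq0,\qquad\A(X)=\A(C),\qquad\pr{X}{S(y)}\le\delta .
\]
Its running time is $O(U^{2.5-c}\log^{O(1)}(1/\delta))$.
\end{theorem}

\section{Algorithm}

We measure progress by function values only. An \emph{$E$-oracle} for $f$ takes a point and does one of two things. Either it returns a point where $f$ is smaller by at least $E/\Ot(1)$, or it correctly reports that the gap is less than $E$. The next lemma shows that $\Ot(\sqrt{V/E})$ calls can do the work of $V/E$ greedy calls.

\begin{lemma}[Path following]\label{lem:path}
Let $f_t=(1-t)f_0+tf_1$ and $\varphi(t)=\min f_t$ for $t\in[0,1]$. Let $V\ge E\ge1$ and assume $\varphi(t)\le(1-t)\varphi(0)+t\varphi(1)+V$ for all $t$. Assume also that at every point with gap at most $7V$ for some $f_t$, we have $|f_1-f_0|\le e^{O(\ell)}$ and an $E$-oracle for that $f_t$. Then $\Ot(\sqrt{V/E})$ oracle calls turn a point with gap at most $E$ for $f_0$ into a point with gap less than $E$ for $f_1$.
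\end{lemma}
\begin{proof}
Let $T=\lceil2\sqrt{V/E}\rceil$ and $J=\Theta(T\ell)$. Put $t_j=1/(1+e^{-j/T})$ for $|j|\le J$, and $t_{-J-1}=0$, $t_{J+1}=1$. At each $t_j$ call the oracle until it reports a gap below $E$. The first and last changes of $t$ are so small that they raise the gap by at most $2$.

Let $d_j=t_{j+1}-t_j$, and let $s_j$ be the slope of the chord of $\varphi$ over $[t_j,t_{j+1}]$. The $s_j$ are nonincreasing, because $\varphi$ is concave. For $-J\le j<J$ we have $d_j\le2d_{j-1}$ and $d_j\le2t_j(1-t_j)/T$. Let $z$ have gap at most $E$ at $t_j$. Since $f_t(z)$ is affine in $t$ and $f_{t_{j-1}}(z)\ge\varphi(t_{j-1})$, the gap of $z$ at $t_{j+1}$ is at most $3E+d_j(s_{j-1}-s_j)$.

The area between the piecewise linear interpolant of $\varphi$ and the chord over $[0,1]$ equals $\frac12\sum_jt_j(1-t_j)(s_{j-1}-s_j)$, and it is at most $V$. Hence $\sum_jd_j(s_{j-1}-s_j)\le4V/T$. So all gaps stay below $7V$, and the number of calls is $\Ot(J+V/(TE))$.
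\end{proof}

When a gap is larger than needed, we shrink it by guessing a ridge term.

\begin{lemma}[Guessing a ridge]\label{lem:ridge}
Let $f$ be convex and $E\ge8$. Suppose $|\nabla f(y_0)|\le e^{O(\ell)}$, and $f(y_1)\le f(y_0)-E+1$ for some $y_1$ with $|y_1-y_0|\le e^{O(\ell)}$. Then for one of the $O(\ell)$ powers of two $\mu\in[e^{-O(\ell)},e^{O(\ell)}]$, the gap of $y_0$ for $f(y)+\mu|y-y_0|^2$ lies in $[E/4,E/2]$.
\end{lemma}
\begin{proof}
The gap $v(\mu)$ exceeds $E/2$ for the smallest $\mu$ and is at most $1$ for the largest. Halving the optimal step for $\mu$ shows, by convexity, that $v(2\mu)\ge v(\mu)/2$.
\end{proof}

\paragraph{The barrier.}
Let $\beta=1/20$, $u=(\delta/U)^4$ and $\epsilon_0=u^2/(4U)$, and let $p=\Theta(\ell)$ be an integer. A \emph{state} is a triple $(y,\Theta,\Gamma)$, with $\Theta\in\R^{L\times L}$ and $\Gamma\in\R^{m\times m}$ positive definite, such that
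\begin{equation}\label{eq:dyson}
\Theta+\beta\,\K_\Gamma[\Theta^{-1}]\preceq S(y).
\end{equation}
For a matrix $C'$ we minimize $F_{C'}=\pr{C'}{S(y)}+\Phi$ over states, where
\[
\Phi=\frac1p\tr\big(\Theta^{-1}\K_\Gamma[\Theta^{-1}]\big)^p-2\log\det\Theta-\log\det\Gamma+\epsilon_0\big(\tr\Theta^{-1}+\tr\Gamma^{-1}\big).
\]
The algorithm uses Lemma~\ref{lem:path} at two levels. The outer level follows the barrier and uses dense linear algebra. The inner level follows a model $\Psi_t$ of the barrier, defined in \eqref{eq:Psi}, and uses only passes.

\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Algorithm 1: Main SOS algorithm.}
\begin{enumerate}
\item Balance the state $(0,\frac u2I,\epsilon_0I)$ by Lemma~\ref{lem:balance}. Let $C_0=\Theta^{-1/2}W\Theta^{-1/2}$.
\item Follow the path from $F_{C_0}$ to $F_C$, and then to $F_{\tau C}$ with $\tau=U^2/\delta$, using the oracle \textsc{Epoch}$(E_1)$.
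\item For $E=E_1/2,E_1/4,\dots$ while $E\ge\kappa^3$, call \textsc{Epoch}$(E)$ until it reports a gap below $E$.
\item Take damped Newton steps and recover $X$, as in Section~\ref{sec:final}.
\end{enumerate}
\textsc{Epoch} (Lemmas~\ref{lem:model} and~\ref{lem:epoch}): balance the state, follow the path from $\Psi_0$ to $\Psi_1$ using the oracle \textsc{Descend}, and move toward the result.

\smallskip
\textsc{Descend} (Lemma~\ref{lem:descend}): perform $\Ot(1)$ \emph{iterations}, each computed by Lemma~\ref{lem:long}.
\end{minipage}}
\end{center}

\section{Properties of the barrier}

Call $C'$ a \emph{cost} if $C'\succeq\delta I$ and $\tr C'\le1/u$. Call a state \emph{regular} if its gap is at most $U^2$ for $F_{C'}$, for some cost $C'$.

\begin{lemma}[Range of the barrier]\label{lem:range}
For a cost $C'$, the function $F_{C'}$ attains its minimum, which equals $\OPT(C')\pm O(U\ell)$. If a state has gap $e\le U^2$, then the first and last terms of $\Phi$ are at most $e+O(U\ell)$, and the eigenvalues of $S(y),\Theta,\Gamma$ lie in $[\exp(-O(\ell)),\exp(O(\ell))]$. The constants do not depend on $p$.
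\end{lemma}
\begin{proof}
If $y^*$ attains $\OPT(C')$, then $((1-u)y^*,\frac u2I,\epsilon_0I)$ is a state, because $\sum_iA_i^2\preceq UI$. Its value is at most $\OPT(C')+O(U\ell)$.

For any state, \eqref{eq:dyson} gives $\Theta\preceq S$ and $\beta\tr\Gamma\le(\tr S)^2$. Hence $F_{C'}\ge\delta\tr S-O(U)\log(2+\tr S)$. So $\tr S\le\exp(O(\ell))$ whenever $F_{C'}\le\OPT(C')+2U^2$, and then the two $\log\det$ terms are at least $-O(U\ell)$. Also $\pr{C'}{S}\ge\OPT(C')$. The remaining terms are nonnegative, which gives the lower bound on $F_{C'}$ and the bounds on these terms. The last term bounds the eigenvalues from below, so the sublevel set is compact.
\end{proof}

We fix $p$ so that $\K_\Gamma[\Theta^{-1}]\preceq2\Theta$ at every regular state.

\paragraph{Tight states.}
A state is \emph{tight} if \eqref{eq:dyson} is an equality. Suppose $(y,\Theta,\Gamma)$ is regular for some $\Theta$, which we need not know. The iteration $\Theta_0=S(y)$, $\Theta_{j+1}=S(y)-\beta\K_\Gamma[\Theta_j^{-1}]$ is decreasing and stays above $\Theta$. Its limit $\Theta_\infty$ is tight. The limit has no larger value of $\Phi$, since $\Phi$ is decreasing in $\Theta$, so it is regular. If $\Theta_j\preceq(1+\epsilon)\Theta_\infty$, then
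\[
\Theta_{j+1}-\Theta_\infty=\beta\K_\Gamma[\Theta_\infty^{-1}-\Theta_j^{-1}]\preceq2\beta\epsilon\,\Theta_\infty .
\]
So the convergence is geometric. We tighten the state after every move.

\paragraph{Local coordinates.}
At a tight regular state, apply the congruence by $\Theta^{-1/2}$ and change the basis of $\R^m$ by $\Gamma^{1/2}$. Then $\Theta=I$, $\Gamma=I$ and $S=I+\beta\Sigma$, where $\Sigma=\K[I]\preceq2I$. The last term of $\Phi$ takes the form $\tr J_1\Theta^{-1}+\tr J_2\Gamma^{-1}$ with $J_1,J_2\succeq0$. Define
\[
W_0=2I+J_1+\Sigma^p+\K[\Sigma^{p-1}],\qquad W=\sum_{j\ge0}\beta^j\K^j[W_0]=W_0+\beta\K[W].
\]
The map $\beta\K$ multiplies the trace of a PSD matrix by at most $1/10$. Therefore
\begin{equation}\label{eq:W}
W\succeq2I,\quad W\succeq\Sigma^{p-1},\quad\K[W]\preceq20W,\quad\text{and}\quad\tr W=\Ot(U)\ \text{if the gap is }\Ot(U).
\end{equation}
Put $N=\cH[\Sigma^{p-1}+\beta W]-I-J_2$ and $M=\cH[W]+J_2$. For symmetric $B\in\R^{L\times L}$ and $G\in\R^{m\times m}$ let
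\[
\mathfrak m_a(B,G)=-\pr WB+\pr NG+a\big(\|B\|_W^2+\|G\|_M^2\big).
\]

\begin{lemma}[Two-sided model]\label{lem:two}
There is $\alpha=O(\ell)$ such that at every tight regular state:
\begin{enumerate}
\item[(a)] For every regular state $(y+h,\Theta',\Gamma')$ there are $B\preceq\Delta(h)$ and $G$, with $\|B\|,\|G\|\le\alpha$, such that $\Phi'-\Phi\ge\mathfrak m_{1/\alpha}(B,G)$.
\item[(b)] If $B\preceq\Delta(h)$ and $\|B\|,\|G\|\le1/\alpha$, then some state $(y+h,\Theta',e^G)$ has $\Phi'-\Phi\le\mathfrak m_\alpha(B,G)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\Theta'=e^Q$ and $\Gamma'=e^G$, and rotate $\R^m$ so that $G=\diag(g_1,\dots,g_m)$. Let $Z=[A_1\ \cdots\ A_m]$, so that $ZZ^\top=\Sigma$. Let $D$ be block diagonal with blocks $g_iI-Q$. With $\phi(x)=e^x-1-x$, put
\[
T=Q+\beta ZDZ^\top,\qquad R=\phi(Q)+\beta Z\phi(D)Z^\top,\qquad V=Q^2+\beta ZD^2Z^\top .
\]
Since the current state is tight, \eqref{eq:dyson} for the new triple reads $T+R\preceq\Delta(h)$.

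\smallskip\noindent\textbf{Step 1.} \emph{$\pr WV$ and $\|T\|_W^2+\|G\|_{\cH[W]}^2$ agree up to absolute constant factors.}
Let $\sigma=\|DZ^\top W^{1/2}\|_F$, so that $\pr WV=\|Q\|_W^2+\beta\sigma^2$. By the triangle inequality and \eqref{eq:W},
\[
\big|\sigma-\|G\|_{\cH[W]}\big|\le(\tr\K[W]Q^2)^{1/2}\le\beta^{-1/2}\|Q\|_W .
\]
Since $\|Z\|^2\le2$, we get $\|T-Q\|_W\le\sqrt2\beta\sigma\le\frac13\|Q\|_W+\|G\|_{\cH[W]}$. So both quantities are comparable to $\|Q\|_W^2+\|G\|_{\cH[W]}^2$.

\smallskip\noindent\textbf{Step 2.} \emph{Expansion of $\Phi$.}
The first term of $\Phi'$ is $f(1,1)$, where $f(a,b)=\frac1p\|e^{-aQ/2}Ze^{bD/2}\|_{2p}^{2p}$. Its partial derivatives at $0$ are $-\tr\Sigma^pQ$ and $\tr\Sigma^{p-1}ZDZ^\top$. So the linear part of $\Phi'-\Phi$ is
\[
-\pr{W_0}Q+\pr{\cH[\Sigma^{p-1}]-I-J_2}G=-\pr WT+\pr NG,
\]
where we used $\pr WT=\pr{W_0}Q+\beta\pr{\cH[W]}G$. Let $\rho$ be the remainder. By Fact~\ref{fac:ineq}, $f$ is convex, and hence $\rho\ge\tr J_2\phi(-G)$. Convexity and the Lieb--Thirring inequality also give
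\[
f(1,1)\le\frac{f(2,0)+f(0,2)}2\le\frac1{2p}\Big(\tr\Sigma^pe^{-2pQ}+\tr\Sigma^{p-1}Ze^{2pD}Z^\top\Big).
\]
The right side has the same constant and linear terms as $f(1,1)$. Since $\Sigma^p,\Sigma^{p-1},J_1\preceq W$, it follows that $\rho\le O(p)(\pr WV+\|G\|_{J_2}^2)$ when $\|Q\|,\|G\|\le1/p$.

\smallskip\noindent\textbf{Step 3.} \emph{Proof of (a).}
By Lemma~\ref{lem:range}, $\|Q\|,\|G\|=O(\ell)$. So for some $a=\Theta(\ell)$ we have $R\succeq V/a$ and $\rho\ge\|G\|_{J_2}^2/a$. Take $B=T+V/a\preceq\Delta(h)$. Then $\|B\|=O(\ell)$ and
\[
\Phi'-\Phi\ge-\pr WB+\pr NG+\big(\pr WV+\|G\|_{J_2}^2\big)/a .
\]
Moreover $\|V/a\|_W^2\le\|V\|\pr WV/a^2=O(\pr WV)$. By Step 1, $\|B\|_W^2+\|G\|_{\cH[W]}^2=O(\pr WV)$.

\smallskip\noindent\textbf{Step 4.} \emph{Proof of (b).}
Take $\alpha\ge2p$ large. For $\|Q\|\le2/\alpha$ we have $\|T-Q\|\le0.3/\alpha$ and $0\preceq R\preceq V\preceq5\alpha^{-2}I$. So $Q\mapsto B-(T-Q)-R$ maps this ball into itself. At a Brouwer fixed point $T+R=B$, which gives a state. Now $\|T-B\|_W^2=\|R\|_W^2\le5\alpha^{-2}\pr WV$, so Step 1 yields $\pr WV=O(\|B\|_W^2+\|G\|_{\cH[W]}^2)$. Finally $-\pr WT\le-\pr WB+\pr WV$, and Step 2 bounds $\rho$.
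\end{proof}

For a cost $C'$, expressed in local coordinates, let $g=\A(C'-W)$. Then
\begin{equation}\label{eq:g}
\pr{C'}{\Delta(h)}-\pr WB=g^\top h+\pr W{\Delta(h)-B}.
\end{equation}

\begin{lemma}[Balancing]\label{lem:balance}
Given a regular state, in time $\Ot(U^{\omega+o(1)})$ we can find a tight state with the same $y$ and no larger $\Phi$ at which the following hold. First, $\cH[W]\succeq I/2$. Second, for every cost $C'$ there are $h$ and $B\preceq\Delta(h)$, with $|h|\le e^{O(\ell)}$ and $\|B\|\le\alpha$, such that
\[
g^\top h+\pr W{\Delta(h)-B}+\|B\|_W^2/\alpha\le\alpha-\mathrm{gap}.
\]
\end{lemma}
\begin{proof}
Let $M'=M+I$. By \eqref{eq:W}, $\pm N\preceq2M'$ and $I\preceq2M-N$. Solve $M'G_0+G_0M'=2N$ and put $\theta=\|G_0\|_{M'}$. Testing this equation on eigenvectors of $G_0$ gives $\|G_0\|\le2$. Cauchy--Schwarz gives $|\pr NG|\le\theta\|G\|_{M'}$ for all $G$. By Lemma~\ref{lem:two}(b), the move $G=-G_0/(2\alpha)$ with $h=0$ and $B=0$ lowers $\Phi$ by at least $\theta^2/(4\alpha)$.

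If $\|G\|\le\alpha$, then $\|G\|_{M'}^2\le3\|G\|_M^2-\pr N{G^2}\le3\|G\|_M^2+\alpha\theta\|G\|_{M'}$. So $\|G\|_{M'}\le2\|G\|_M+\alpha\theta$, and
\begin{equation}\label{eq:Gpart}
\pr NG+\|G\|_M^2/\alpha\ge-2\alpha\theta^2 .
\end{equation}
Apply Lemma~\ref{lem:two}(a) with $h=0$, so that $B\preceq0$. It shows that $\Phi$ is within $2\alpha\theta^2$ of its minimum for this $y$. Hence repeating the move converges geometrically, and $\theta\le1/10$ after $\Ot(1)$ moves. We stop at that point.

Taking $G=vv^\top$ gives $N\succeq-M'/10$. With $N\preceq1.05\,\cH[W]-I-J_2$, this yields $\cH[W]\succeq I/2$. The second claim is Lemma~\ref{lem:two}(a) at the minimizer of $F_{C'}$, combined with \eqref{eq:g} and \eqref{eq:Gpart}.
\end{proof}

\section{The model problem of an epoch}\label{sec:model}

Fix a balanced state with gap $\Ot(U)$, and change the basis of $\R^m$ by $\cH[W]^{-1/2}$. By \eqref{eq:W} and Lemma~\ref{lem:balance},
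\begin{equation}\label{eq:bal}
\cH[W]=I,\quad W\succeq2I,\quad\K[I]\preceq4I,\quad\K[W]\preceq40W,\quad\tr W=\Ot(U).
\end{equation}
These imply
\begin{equation}\label{eq:sqrt}
\K[W]\preceq\Ot(\sqrt U)\,I .
\end{equation}
Indeed, let $v$ be a unit vector and $(w,e)$ an eigenpair of $W$. The functional $h\mapsto\sqrt w\,e^\top\Delta(h)v$ has norm at most $1$, so this pair contributes at most $1$ to $v^\top\K[W]v$. Only $\Ot(\sqrt U)$ pairs have $w\ge\sqrt U$, and the others together contribute at most $4\sqrt U$.

Within an epoch, $y$ denotes the displacement from the fixed state. Let $W'=W-I$, $\Delta=\Delta(y)$ and $Y=(I+\Delta)^{-1}$. For $\mu\in[e^{-O(\ell)},e^{O(\ell)}]$ and a large integer $q=\Theta(\ell)$, define the convex function
\begin{equation}\label{eq:Psi}
\Psi_t(y)=t\,g^\top y+\mu|y|^2+\tr W'\psi(\Delta)+\tr\psi_0(\Delta)+\tfrac1q\tr(Y/4)^q .
\end{equation}
We call the last term the \emph{wall}. It is negligible when $Y\preceq2I$. At the start of the epoch we compute $W'^{1/2}$, $PWP^\top$, $PP^\top$, $\A(W)$ and $\cH[I]$.

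Call $y$ \emph{moderate} if $\Psi_t(y)\le O(E_1)$ and $\min\Psi_t\ge-E_1$. Because of the ridge term, such a point has $|y|\le e^{O(\ell)}$. We allow a second ridge, and write $\Psi(y)=\Psi_t(y)+\mu'|y-y_0|^2$ and $\bar\mu=\mu+\mu'$. At a moderate $y$, define
\[
R=\begin{pmatrix}W'^{1/2}Y\\Y^{1/2}\\Y^{1/2}(Y/4)^{q/2}\end{pmatrix},\qquad R_0=\begin{pmatrix}W'^{1/2}\\I\\0\end{pmatrix},\qquad\bar\Delta(h)=Y^{1/2}\Delta(h)Y^{1/2},
\]
\[
X=Y^{-1/2}R^\top RY^{-1/2}=Y^{1/2}W'Y^{1/2}+I+(Y/4)^q\succeq I .
\]
The local norm and the local model at $y$ are
\[
|h|_H^2=\|\bar\Delta(h)\|_X^2+\bar\mu|h|^2,\qquad\M(h)=\nabla\Psi(y)^\top h+\tr X\psi(\bar\Delta(h))+\bar\mu|h|^2 .
\]
We set $\M(h)=\infty$ unless $\bar\Delta(h)\succ-I$. Note that $\|\bar\Delta(h)\|_X=\|R\Delta(h)Y^{1/2}\|_F$.

\begin{lemma}[Sandwich]\label{lem:sand}
Whenever $\bar\Delta(h)\succ-I$,
\[
\nabla\Psi(y)^\top h+\tr X\psi_0(\bar\Delta(h))+\bar\mu|h|^2\ \le\ \Psi(y+h)-\Psi(y)\ \le\ \M(qh)/q .
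\]
\end{lemma}
\begin{proof}
The Bregman divergences of the third and fourth terms of \eqref{eq:Psi} are exactly $\tr Y^{1/2}W'Y^{1/2}\psi(\bar\Delta)$ and $\tr\psi_0(\bar\Delta)$. The wall is convex in $Y$, so its divergence is at least $\tr(Y/4)^q\psi(\bar\Delta)$. By Lieb--Thirring and $(1+x)^q\ge1+qx$, its divergence is at most $\tr(Y/4)^q\psi(q\bar\Delta)/q$. Now use $\psi_0(x)\le\psi(x)\le\psi(qx)/q$.
\end{proof}

\begin{lemma}[Few directions move]\label{lem:few}
At a moderate point, $\|Y\|\le8$ and
\[
\|W^{1/2}(I-Y)\|_F^2+\|R-R_0\|_F^2=\Ot(E_1).
\]
All but $\Ot(E_1)$ eigenvalues of $\Delta$, and of $H/(1+\bar\mu)-I$, lie in $[-1/10,1/10]$.
\end{lemma}
\begin{proof}
We have $\Psi_t(y)+\Psi_t(0)-2\Psi_t(y/2)=O(E_1)$, and by convexity every term of \eqref{eq:Psi} contributes a nonnegative amount. The wall is negligible at $y/2$. So $\tr(Y/4)^q=\Ot(E_1)$, which gives $\|Y\|\le8$. The third term contributes $\tr W'(I-Y)^2(I+Y)^{-1}$. Since $2I\preceq W\preceq2W'$, the Frobenius bounds and the claim about $\Delta$ follow.

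By \eqref{eq:bal}, the map $h\mapsto R_0\Delta(h)$ is an isometry, and
\[
\sum_i\|RA_iY^{1/2}-R_0A_i\|_F^2\le64\|R-R_0\|_F^2+80\|W^{1/2}(I-Y^{1/2})\|_F^2=\Ot(E_1).
\]
So all but $\Ot(E_1)$ singular values of $h\mapsto R\Delta(h)Y^{1/2}$ are within $1/30$ of $1$.
\end{proof}

By Fact~\ref{fac:out}, the matrices $R$ and $Y^{\pm1/2}$ are therefore accessible.

\begin{lemma}[Local data]\label{lem:data}
Let $y$ be moderate and $\epsilon=1/\poly(\kappa)$. In $\Ot(1)$ passes we can obtain:
\begin{enumerate}
\item a matrix $\wt H$ with $(1-\epsilon)H\preceq\wt H\preceq(1+\epsilon)H$ and a spectral projector $\Pi$ of $\wt H$, such that $\wt H^{-1/2}$ and $\Pi$ are accessible, $I-\Pi$ has rank $\Ot(E_1)$, and $\wt H^{-1}\Pi\preceq2I$;
\item a vector $\widehat g$ with $|\widehat g-\nabla\Psi(y)|_{H^{-1}}\le\epsilon$;
\item the value $\Psi(y+h)-\Psi(y)$ up to $\epsilon$, provided $y+h$ is moderate, $|h|_H\le\poly(\kappa)$ and $\bar\Delta(h)\succeq-I/2$.
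\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Pi_0$ project onto the bulk of $\Delta$, where $\frac23I\preceq Y\preceq2I$.

\smallskip\noindent\textbf{Hessian.}
The matrix $(R-R_0)Y^{-1/2}$ is a thin matrix plus a matrix of squared Frobenius norm $\Ot(E_1)$. Keeping its large singular values gives $\wt R$ with $\wt R-R_0$ thin and $\|(R-\wt R)Y^{-1/2}\|\le\epsilon/10$. Let $\wt R_2$ be the second block of $\wt R$, and define
\[
|h|_{\wt H}^2=\|\wt R\Delta(h)\wt R_2^\top\|_F^2+\bar\mu|h|^2 .
\]
This approximates $|h|_H^2$ as claimed, because $\|\bar\Delta(h)\|_F\le|h|_H$. By \eqref{eq:had},
\[
\wt H=A\big((P\wt R^\top\wt RP^\top)\circ(P\wt R_2^\top\wt R_2P^\top)\big)A^\top+\bar\mu I .
\]
The two factors are thin updates of $PWP^\top$ and $PP^\top$, so $\wt H$ is accessible. Apply Fact~\ref{fac:out} to $\wt H/(1+\bar\mu)-I$, and let $\Pi$ project onto its bulk.

Splitting $\R^m$ by $\Pi$ gives the following bound. If $\mathcal Q$ is linear and $\|\mathcal Q(h)\|_F=O(|h|_H)$, then
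\begin{equation}\label{eq:split}
\sum_i\|\mathcal Q(\wt H^{-1/2}e_i)\|_F^2\le2\sum_i\|\mathcal Q(e_i)\|_F^2+\Ot(E_1).
\end{equation}

\smallskip\noindent\textbf{Gradient.}
Apart from explicit terms, $\nabla\Psi(y)$ is $-\A(YW'Y+Y+Y(Y/4)^q)$. The last matrix is thin up to a negligible part on the bulk, and $\A$ of a thin matrix costs $O(1)$ passes.

Put $Z=(I-Y)\Pi_0$ and $\Delta_0=\Delta\Pi_0$. Modulo thin matrices, $Y=I-Z$ and $Z=\Delta-Z\Delta_0$. Hence, modulo thin matrices and transposition of summands,
\[
YW'Y+Y=W-(2W'+I)\Delta+2YW'Z\Delta_0+ZW'Z(I+2\Delta_0)+Z\Delta_0 .
\]
The first two terms have explicit images under $\A$. Up to a factor of $2$, each of the other three is a product $Z_0Z_1Z_2$, where $(Z_0,Z_1,Z_2)$ is one of
\[
(YW'^{1/2},\,W'^{1/2}Z,\,\Delta_0),\qquad(I,\,ZW'^{1/2},\,W'^{1/2}Z(I+2\Delta_0)),\qquad(I,\,Z,\,\Delta_0).
\]
In each case $\|Z_1\|_F^2,\|Z_2\|_F^2=\Ot(E_1)$. So we can find a projector $\Pi_1$ with $I-\Pi_1$ thin and $\|Z_1\Pi_1\|,\|\Pi_1Z_2\|\le1$. We handle $Z_0Z_1(I-\Pi_1)Z_2$ exactly. We replace the rest by the thin matrix $Z_0Z_1\Pi_1\Omega\Omega^\top\Pi_1Z_2$, for a sketch $\Omega$ of dimension $s$.

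By Fact~\ref{fac:gauss}, the inner product of the error with $h$ has mean zero and variance at most $2\|\mathcal Q(h)\|_F^2/s$, where $\mathcal Q(h)=\Pi_1Z_2\Delta(h)Z_0Z_1\Pi_1$. In the first case $\|\mathcal Q(h)\|_F\le\|R\Delta(h)\Delta_0\|_F\le|h|_H$, and by \eqref{eq:bal},
\[
\sum_i\|RA_i\Delta_0\|_F^2\le2\|R-R_0\|_F^2+80\|W^{1/2}\Delta_0\|_F^2=\Ot(E_1).
\]
In the other two cases $\|\mathcal Q(h)\|_F\le\|\Pi_0\Delta(h)\Pi_0\|_F\le2|h|_H$ and $\sum_i\|\mathcal Q(e_i)\|_F^2\le4\|Z_2\|_F^2$. By \eqref{eq:split}, the expected squared error in the $\wt H^{-1}$-norm is $\Ot(E_1/s)$. So $s=\sqrt U\poly(\kappa)$ suffices.

\smallskip\noindent\textbf{Value.}
Add $\widehat g^\top h$, computed with a smaller $\epsilon$, to the Bregman divergences of the terms of $\Psi$. The divergence of the wall is read off the outliers of $\Delta(y)$ and $\Delta(y+h)$. The two divergences displayed in the proof of Lemma~\ref{lem:sand} are traces of PSD matrices, and are at most $\poly(\kappa)$. These matrices are accessible, since $\|\bar\Delta(h)\|_F\le\poly(\kappa)$. Fact~\ref{fac:gauss} estimates their traces.
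\end{proof}

\section{Computing a long step efficiently}

A Newton step lowers $\Psi$ by a constant. To gain about $E_0$ we minimize the nonlinear model $\M$. This takes $\poly(\kappa)$ sequential operations, so we cannot afford a pass for each of them. Let $\nu=\kappa^{-10}$, and let $h_+$ minimize $\M(h)+\nu|h|_H^2$.

\begin{lemma}[Long step]\label{lem:long}
Let $y$ be moderate, $|\nabla\Psi(y)|_{H^{-1}}\le2E_0$ and $\epsilon=1/\poly(\kappa)$. With $\Ot(1)$ passes and $U^{3/2}\poly(\kappa)$ further operations we can find $h$ such that $|h-h_+|_H\le\epsilon$ and $\M(h)\le\M(h_+)+\epsilon$.
\end{lemma}
\begin{proof}
Substitute $h=\wt H^{-1/2}z$. Put $\bar P=PY^{1/2}$, $\bar A=\wt H^{-1/2}A$ and $\bar R=RY^{-1/2}$, so that $X=\bar R^\top\bar R$. Define
\[
D(z)=\bar\Delta(h)=\bar P^\top\diag(\bar A^\top z)\bar P,\qquad\B(z)=\bar RD(z).
\]
Then $\|D(z)\|_F\le\|\B(z)\|_F\le2|z|$. A star denotes the adjoint map.

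\smallskip\noindent\textbf{Step 1. Gradient descent.}
The objective $f(z)=\M(h)+\nu|h|_H^2$ is $\nu$-strongly convex, and $f(0)=0$. On the set $\{f\le1\}$, both $|z|$ and $\tr\psi(D)$ are at most $\poly(\kappa)$, where $D=D(z)$. Hence $I+D\succeq I/\poly(\kappa)$ there.

The second derivative of $\tr X\psi(D)$ along $\dot z$ is $2\|\bar R(I+D)^{-1}D(\dot z)(I+D)^{-1/2}\|_F^2$, and $\bar R(I+D)^{-1}=\bar R-\B(z)(I+D)^{-1}$. So $f$ is $\poly(\kappa)$-smooth on a $1/\poly(\kappa)$-neighborhood of that set. Gradient descent from $0$ therefore stays in the set and reaches the required accuracy in $\poly(\kappa)$ steps, as long as each gradient has error at most a suitable $1/\poly(\kappa)$.

With $Z=D(I+D)^{-1}$, the gradient of $\tr X\psi(D)$ in $D$ is $XZ+ZX-ZXZ$, and $Z=D-DZ$. By Lemma~\ref{lem:data}, up to any desired error $1/\poly(\kappa)$,
\[
\nabla f(z)=\wt H^{-1/2}\widehat g+2(1+\nu)z-\mathcal N(z),\qquad\mathcal N(z)=2\B^*(\bar RDZ)+D^*(ZXZ).
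\]
It remains to estimate $\mathcal N(z)$.

\smallskip\noindent\textbf{Step 2. Splitting the tensor.}
Let $\B_1(z)=R_0\Delta(\wt H^{-1/2}\Pi z)Y^{1/2}$ and
\[
\B_2(z)=\B(z)-\B_1(z)=(R-R_0)\Delta(\wt H^{-1/2}\Pi z)Y^{1/2}+\B((I-\Pi)z).
\]
Both maps have norm $O(1)$ as maps into the Frobenius norm. By \eqref{eq:bal} and Lemmas~\ref{lem:few} and~\ref{lem:data},
\begin{equation}\label{eq:B}
\sum_i\|\B_2(e_i)\|_F^2=\Ot(E_1),\qquad\sum_i\B_1(e_i)^\top\B_1(e_i)\preceq2Y^{1/2}\K[W]Y^{1/2}\preceq160X .
\end{equation}
Using \eqref{eq:sqrt} for $\B_1$, we also get
\begin{equation}\label{eq:lev}
\sum_iD(e_i)^2\preceq\sum_i\B(e_i)^\top\B(e_i)\preceq\Ot(E_1)\,I .
\end{equation}

\smallskip\noindent\textbf{Step 3. Sketched products.}
Consider the bilinear maps
\begin{align*}
b_1(z,v)&=D(z)v=\bar P^\top\big((\bar A^\top z)\circ(\bar Pv)\big),\\
b_2(v,v')&=D^*(vv'^\top)=\bar A\big((\bar Pv)\circ(\bar Pv')\big),\\
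b_3(x,v)&=\B_2^*(xv^\top)=\bar A\big((PR^\top x)\circ(\bar Pv)\big)-\Pi\bar A\big((PR_0^\top x)\circ(\bar Pv)\big).
\end{align*}
We measure the output of $b_1$ in the norm $|\cdot|_X\ge|\cdot|$, and everything else in the Euclidean norm. Each of the three tensors has squared Frobenius norm $O(U)$. By \eqref{eq:B} and \eqref{eq:lev}, fixing either argument to a unit vector leaves a matrix of squared Frobenius norm $\Ot(E_1)$.

Let $\Omega,\Omega'$ be fresh independent sketches of dimension $s$. Expanding by bilinearity and using Fact~\ref{fac:gauss},
\begin{equation}\label{eq:sketch}
\E\,\big|b_j(\Omega\Omega^\top a,\Omega'\Omega'^\top a')-b_j(a,a')\big|^2\le\Ot\Big(\frac{E_1}s+\frac U{s^2}\Big)|a|^2|a'|^2 .
\end{equation}
So $s=\sqrt U\poly(\kappa)$ gives any desired relative error and failure probability $1/\poly(\kappa)$. In particular, we can solve $(I+D)v=r$ to such an error. We use $\poly(\kappa)$ steps $v\gets v+\eta(r-v-b_1(z,v))$ with $\eta=1/\poly(\kappa)$, and sketch $b_1$ in each step.

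\smallskip\noindent\textbf{Step 4. An unbiased estimator.}
The map $(x,v)\mapsto\B_1^*(xv^\top)$ may have heavy slices, so we do not sketch it. Instead we arrange that its first argument is a random \emph{probe} drawn in advance. Let $\zeta\in\R^{3L}$ and $\xi\in\R^L$ be standard Gaussian, and put
\[
K_\zeta w=\B_1^*(\zeta w^\top),\qquad v=Z\bar R^\top\zeta,\qquad v'=Z\xi,\qquad x=\bar RD\xi .
\]
Then $\E\,\zeta(Dv)^\top=\E\,xv'^\top=\bar RDZ$ and $\E\,vv^\top=ZXZ$. Therefore
\begin{equation}\label{eq:est}
\mathcal N(z)=\E\big[\,2K_\zeta\,b_1(z,v)+2b_3(x,v')+b_2(v,v)\,\big].
\end{equation}
Let $K=K_\zeta X^{-1/2}$. By \eqref{eq:B}, $\E K^\top K\preceq160I$. Also $a^\top(\E KK^\top)a=\|\B_1(a)X^{-1/2}\|_F^2=O(|a|^2)$. By Fact~\ref{fac:gauss}, $\|K\|=O(\sqrt{\log U})$ with Gaussian tails. The vectors $v,v',x$ are Gaussian with mean square $\poly(\kappa)$. So the estimator in \eqref{eq:est} has variance $\poly(\kappa)$, and averaging over $\poly(\kappa)$ fresh probes suffices.

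We compute $v$ and $v'$ by solving systems with right-hand sides $D\bar R^\top\zeta$ and $D\xi$, and we sketch the three products in \eqref{eq:est}. The error in $b_1$ is small in the $X$-norm, so it remains small after $K_\zeta$ is applied. In total the descent uses $\poly(\kappa)$ probes and sketches. We choose the sample sizes so that all estimates succeed with probability $9/10$.

\smallskip\noindent\textbf{Step 5. Implicit vectors.}
Draw all probes and sketches before the descent starts. For a vector $w$, let $J_w=\bar P^\top\diag(\bar Pw)\bar A^\top$, so that $J_wz=D(z)w$. With $\zeta,\xi$ ranging over all probes, define three lists of $\poly(\kappa)$ matrices:
\[
\mathcal Z=\{\wt H^{-1/2}\widehat g,\ \bar A,\ \Pi\bar A,\ K_\zeta\bar P^\top\},\qquad
\mathcal V=\{\bar P^\top\}\cup\{J_{\bar R^\top\zeta}M,\ J_\xi M:M\in\mathcal Z\},\qquad
\mathcal X=\bar R\,\mathcal V .
\]
We store each vector of type $z$, $v$ or $x$ as a sum $\sum_MMc_M$ over $\mathcal Z$, $\mathcal V$ or $\mathcal X$, keeping only the coefficient vectors $c_M$. The lists are closed under all operations above:
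\begin{itemize}
\item $b_1$ returns a vector of the form $\bar P^\top c$, and $K_\zeta$ is applied only to such vectors;
\item $b_2$ and $b_3$ return vectors of the form $\bar Ac+\Pi\bar Ac'$;
\item the vectors $D\bar R^\top\zeta$, $D\xi$ and $x$ have the same coefficients as $z$.
\end{itemize}

For each sketch $\Omega$ we precompute $\Omega^\top M$ for all $M$ in the relevant list. We also precompute whichever of $\bar A^\top\Omega$, $\bar P\Omega$, $PR^\top\Omega$ and $PR_0^\top\Omega$ is needed. Each listed matrix is a product of $O(1)$ fixed accessible matrices and diagonal matrices, and only the diagonal factors depend on the probes. There are $\sqrt U\poly(\kappa)$ columns altogether. So the entire precomputation can be batched into $\Ot(1)$ passes.

Afterwards a sketched product costs $Us\poly(\kappa)=U^{3/2}\poly(\kappa)$. The vectors to which a probe or sketch is applied depend only on those used earlier, so the independence required in Steps 3 and 4 holds. Finally, $\Ot(1)$ passes write $h$ out explicitly.
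\end{proof}

\section{Correctness}

\subsection{The inner oracle}

A bounded step need not make much progress even when the gap is $E_0$, because the minimizer may have a far larger slack in a few directions. We show that in this case the step enlarges the slack in all of these directions at once.

\begin{lemma}[\textsc{Descend}]\label{lem:descend}
At moderate points there is an $E_0$-oracle for $\Psi_t$ that uses $\Ot(1)$ passes and $U^{3/2}\poly(\kappa)$ further operations.
\end{lemma}
\begin{proof}
Let $y_0$ be the given point. Let $\alpha'=O(\ell)$ be large enough that $I+\bar\Delta(h)\preceq e^{\alpha'/2}I$ whenever $y$ and $y+h$ are moderate. Put $\eta=1/(12\alpha')$.

For each guess $\mu'$ from Lemma~\ref{lem:ridge}, start at $y_0$ and perform $O(\ell)$ iterations $y\gets y+h/q$ on $\Psi$. If $|\widehat g|_{\wt H^{-1}}\ge E_0$, take $h$ in the direction $-\wt H^{-1}\widehat g$ with $|h|_{\wt H}=1/2$. Then $\M(h)\le-E_0/4$. Otherwise take $h$ from Lemma~\ref{lem:long} with $\epsilon=1/\kappa$.

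By Lemma~\ref{lem:sand}, an iteration changes $\Psi$ by at most $\M(h)/q\le1/\kappa$. Since $\Psi_t\le\Psi$ with equality at $y_0$, all iterates are moderate. By Lemma~\ref{lem:data} we can track $\Psi(y_0)-\Psi(y)$ up to an error of $1$. We return $y$ as soon as this estimate reaches $\eta E_0/(100q)$. If that never happens, we report a gap below $E_0$.

Suppose this report is wrong. For one of the guesses, the gap of $y_0$ for $\Psi$ lies in $[E_0/4,E_0/2]$. Throughout that run the gap stays in $[E_0/8,E_0]$, every iteration uses Lemma~\ref{lem:long}, and
\begin{equation}\label{eq:nogain}
\M(h_+)\ge-\eta E_0/50 .
\end{equation}
Fix one of these iterations. Let $y+h^*$ minimize $\Psi$, and put
\[
Z=I+\bar\Delta(h^*),\qquad\lambda=\max(1,\|Z\|),\qquad B=\min(\bar\Delta(h^*),\alpha').
\]
Lemmas~\ref{lem:psi} and~\ref{lem:sand} give
\[
-qE_0\le\M(\eta h^*)\le-\eta E_0/8-\eta^2\big(\|B\|_X^2+\bar\mu|h^*|^2\big).
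\]
Since $\bar\Delta(h^*)^2\preceq\lambda^2B^2$, it follows that $|h^*|_H=\Ot(\lambda\kappa)$. If $\lambda\le\kappa^4$, then $\nu|\eta h^*|_H^2=\Ot(1)$, and comparing $h_+$ with $\eta h^*$ contradicts \eqref{eq:nogain}. So $\lambda>\kappa^4$ in every iteration.

We now show that the iteration at least halves $\lambda$. Comparing $h_+$ with $0$ gives $\nu|h_+|_H^2\le E_0$, so $\nu|h_+|_H\le\kappa^{-4}$. Also $\nabla\M(h_+)=-2\nu Hh_+$. Let $Y_+=(I+\bar\Delta(h_+))^{-1}$. For any $h'$ with $Z'=I+\bar\Delta(h')\succ0$, the matrix $Z'^{-1}-2Y_++Y_+Z'Y_+$ is PSD. Its inner product with $X\succeq I$ is at most the Bregman divergence of $\M$ from $h_+$ to $h'$. Hence
\[
\|Z'^{-1}-2Y_++Y_+Z'Y_+\|\le\M(h')-\M(h_+)+2\nu|h_+|_H|h'|_H .
\]
Taking $h'=0$ gives $\|Y_+\|\le1+\kappa$. Taking $h'=\eta h^*$, for which $Z'\succeq\eta Z$, gives
\[
\|Y_+ZY_+\|=\Ot(\kappa^2+\lambda\kappa^{-3})=\Ot(\lambda\kappa^{-2}).
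\]
Therefore $\|Z^{1/2}Y_+Z^{1/2}\|\le\|Z\|^{1/2}\|Y_+ZY_+\|^{1/2}=\Ot(\lambda/\kappa)$. The new slack satisfies $I+\bar\Delta(h)/q\succeq Y_+^{-1}/(2q)$, so the next value of $\lambda$ is $\Ot(\lambda/\kappa)\le\lambda/2$.

Initially $\lambda\le e^{O(\ell)}$. So $\lambda\le\kappa^4$ after $O(\ell)$ iterations, a contradiction.
\end{proof}

\subsection{The outer oracle}

\begin{lemma}[Solving the model]\label{lem:model}
Assume \eqref{eq:bal}, $|g|\le e^{O(\ell)}$ and $16E_0\le E\le E_1$. Suppose some $h$ with $|h|\le e^{O(\ell)}$ and $\Delta(h)\succeq-I/2$ satisfies $g^\top h+\tr W\psi(\Delta(h))\le-E$. Then with $\Ot(U^{1/4})$ calls to \textsc{Descend} and $\Ot(U^{\omega+o(1)})$ further operations we can find $y$ such that
\[
|y|\le e^{O(\ell)},\qquad g^\top y+\tr W\psi_0(\Delta(y))\le-E/8 .
\]
\end{lemma}
\begin{proof}
The wall is negligible at $0$ and at $h$. By Lemma~\ref{lem:ridge}, for one of $O(\ell)$ values of $\mu$ the gap of $0$ for $\Psi_1$ lies in $[E/4,E/2]$. For this value, $-E\le\min\Psi_t\le1$ for all $t\in[0,1]$, and the gap of $0$ for $\Psi_0$ is at most $1$. All points with gap at most $7E$ are moderate.

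So Lemma~\ref{lem:path} applies with $V=E$ and the $E_0$-oracle of Lemma~\ref{lem:descend}. After $\Ot(\sqrt{E/E_0})=\Ot(U^{1/4})$ calls it yields $y$ with $\Psi_1(y)\le1-E/4+E_0\le-E/8$. This $y$ is as required, since $\psi_0\le\psi$. We try every value of $\mu$, abort any run that exceeds the time bound, and check the results by dense linear algebra.
\end{proof}

\begin{lemma}[\textsc{Epoch}]\label{lem:epoch}
Let $C'$ be a cost and $\kappa^3\le E\le E_1$. At states with gap $\Ot(U)$ there is an $E$-oracle for $F_{C'}$ whose cost is that of Lemma~\ref{lem:model}.
\end{lemma}
\begin{proof}
Balance the state. If this lowers $F_{C'}$ by $E/2$, we are done. Otherwise, if the original gap was at least $E$, the gap is still at least $E/2$. Take $h$ from Lemma~\ref{lem:balance}. By Part 1 of Lemma~\ref{lem:psi}, $h/(2\alpha)$ satisfies the hypothesis of Lemma~\ref{lem:model} with $E/(8\alpha)$ in place of $E$. So if that lemma finds nothing, we correctly report a gap below $E$.

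Suppose it finds a vector $h'$. Take $\alpha'=O(\ell)$ with $I+\Delta(h')\preceq e^{\alpha'/2}I$, and put $B=\min(\Delta(h'),\alpha')$ and $\eta=1/(4\alpha\alpha')$. Apply Lemma~\ref{lem:two}(b) to $\eta h'$, $\eta B$ and $G=0$. By \eqref{eq:g} and Part 2 of Lemma~\ref{lem:psi}, moving by $\eta h'$ and tightening changes $F_{C'}$ by at most
\begin{equation}\label{eq:move}
\eta\big(g^\top h'+\pr W{\Delta(h')-B}+\alpha\eta\|B\|_W^2\big)\le\eta\big(g^\top h'+\tr W\psi_0(\Delta(h'))\big).
\end{equation}
The right side is at most $-E/\Ot(1)$.
\end{proof}

\subsection{Proof of correctness}\label{sec:final}

We show that the output of Algorithm~1 is as stated in Theorem~\ref{thm:main}.

The initial state has gap $\Ot(U)$ for $F_C$. After balancing, $\Theta\preceq S(0)=I$. So $C_0\succeq2I$, and $\tr C_0=\pr{C_0}{S(0)}\le1.1\tr W=\Ot(U)$. Thus $C_0$ is a cost. It has $g=0$, so the gap for $F_{C_0}$ is at most $\alpha$ by Lemma~\ref{lem:balance}.

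On the segment from $C_0$ to $C$ we have $0\le\OPT\le\Ot(U)$. On the segment from $C$ to $\tau C$, the function $\OPT$ is affine. By Lemma~\ref{lem:range}, both segments satisfy the hypotheses of Lemma~\ref{lem:path} with $V=\Ot(U)$. So Line 2 makes $\Ot(\sqrt{U/E_1})$ calls to \textsc{Epoch} and ends with a gap below $E_1$ for $F_{\tau C}$. Line 3 makes $\Ot(1)$ further calls and ends with a gap below $2\kappa^3$.

In Line 4 we balance the state and work in the coordinates \eqref{eq:bal}. If $|g|>1/4$, then $h'=-g/(16|g|)$ satisfies $g^\top h'+\tr W\psi_0(\Delta(h'))\le-1/128$. By \eqref{eq:move}, a step along $h'$ lowers $F_{\tau C}$ by $1/\Ot(1)$, and we repeat. After $\Ot(\kappa^3)$ steps we have $|g|\le1/4$. We then return the current $y$ and
\[
X=\frac1\tau\Big(W+\frac{W\Delta(g)+\Delta(g)W}2\Big),
\]
transformed back to the original coordinates.

Since $\cH[W]=I$, we have $\tau\A(X)=\A(W)+g=\tau\A(C)$. Since $\|W^{1/2}\Delta(g)W^{-1/2}\|\le|g|\le1/4$, we have $0\preceq X\preceq2W/\tau$. Finally $0\prec S\preceq1.1I$ in local coordinates, so $\pr XS=\Ot(U)/\tau\le\delta$. The algorithm calls fewer than $U^2$ randomized subroutines, and a union bound gives the success probability. \qed

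\section{Time complexity}\label{sec:time}

\subsection{Total time}

Let $\kappa^{a}$ bound all the $\poly(\kappa)$ factors above. The constant $a$ does not depend on $\gamma$. By Fact~\ref{fac:mm}, a pass costs $U^{2+2a^2\gamma^2+o(1)}$. There are $\Ot(U^{1/4}/\kappa)$ epochs, and each makes $\Ot(U^{1/4})$ calls to \textsc{Descend}. Up to $\Ot(U^{o(1)})$ factors, the total time is
\[
\underbrace{U^{1/4-\gamma}\cdot U^{9/4}}_{\text{dense work in epochs}}
+\underbrace{U^{1/2-\gamma}\cdot U^{2+2a^2\gamma^2}}_{\text{passes}}
+\underbrace{U^{1/2-\gamma}\cdot U^{3/2+a\gamma}}_{\text{sketched products}}
+\underbrace{U^{3\gamma}\cdot U^{9/4}}_{\text{Line 4}} .
\]
The saving in the number of passes is linear in $\gamma$, whereas the extra cost of a pass is quadratic in $\gamma$. So for sufficiently small $\gamma\le1/(4a^2)$, every term is at most $U^{2.5-\gamma/2}$. This proves Theorem~\ref{thm:main} with $c=\gamma/3$. \qed

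\medskip
For \eqref{eq:sos} we do not need to be given a starting point.

\begin{corollary}[SOS optimization]
Let \eqref{eq:sos} be given in an interpolant basis. Assume Slater's condition, and assume that $\|x\|_1\le R$ for every feasible $x$. In time $U^{2.5-c}\log^{O(1)}(1/\delta)$ we can find, with high probability, a point $x\in\Sigma_{n,2d}$ with
\[
\pr cx\le\OPT+\delta R\|c\|_\infty,\qquad\|Ax-b\|_1\le8\delta L(LR\|A\|_\infty+\|b\|_1).
\]
\end{corollary}
\begin{proof}
The initialization lemma of \cite[Appendix A]{jnw22} constructs a program of the same form, with $P$ replaced by $\diag(P,1,1)$, together with a point on its logarithmic central path. It states that any solution of this program with duality gap $\delta^2$ yields the two bounds above. At a central point our normalization gives $C=I$, so Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Comparison with previous results}

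The table uses $\omega=9/4$ and omits logarithmic and $U^{o(1)}$ factors.
\begin{center}
\begin{tabular}{lll}
\hline
Algorithm & Running time & Worst case over $n,d$\\
\hline
\cite{py19} & $L^{1/2}U^{2.25}$ & $U^{2.75}$\\
\cite{jnw22} & $L^{1/2}U^2+LU^{1.75}$ & $U^{2.75}$\\
This paper & $U^{2.5-c}$ & $U^{2.5-c}$\\
\hline
\end{tabular}
\end{center}
Our bound is the smallest of the three whenever $U\le L^{4/3}$. When $U$ is much larger, as for constant degree, the bound of \cite{jnw22} is better. The sparse solver of \cite{sz26b} has exponent $313/108\approx2.9$ for SDPs of the shape that arises from a fixed number of variables.

\section{Weighted SOS and other semidefinite programs}

In each case below, the matrix $C$ of Theorem~\ref{thm:main} comes from a strictly feasible pair. The condition number of $C$ enters only the logarithmic factor.

\paragraph{Weighted SOS.}
With weights $f_1,\dots,f_k$, the dual cone is described by the $k$ conditions $P_j^\top\diag(f_j\circ s)P_j\succeq0$ \cite{py19}. Take $P=\diag(P_1,\dots,P_k)$ and absorb the weights into $A$. The resulting problem has size $kU$, so the time is $(kU)^{2.5-c}\log^{O(1)}(1/\delta)$.

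\paragraph{Low-rank and sparse constraints.}
If the constraint matrices are given as signed sums of $U$ rank-one matrices in total, take the corresponding vectors as the rows of $P$. A symmetric pair of nonzero entries is a difference of two rank-one matrices, so this also covers $U$ nonzero entries. The objective matrix may be dense. This completes the proof of Theorem~\ref{thm:informal}.

\paragraph{Max-Cut and theta.}
Let $\mathcal L$ be the Laplacian of a graph on $N$ vertices. For $\max\{\pr{\mathcal L}X:\diag(X)=1,\ X\succeq0\}$ we have $P=A=I$. The pair $X=I$, $S=2\|\mathcal L\|_FI-\mathcal L$ is strictly feasible and gives a matrix $C$ with condition number at most $3$. So the Max-Cut relaxation is solved to relative accuracy $\delta$ in time $N^{2.5-c}\log^{O(1)}(1/\delta)$. In the same way, the theta function of a graph with $N$ vertices and $M$ edges takes time $(N+M)^{2.5-c}\log^{O(1)}(1/\delta)$.

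\section{Discussion of Bottleneck}

Two costs separate our bound from $U^\omega$. The first is that the barrier is balanced by dense linear algebra almost $U^{1/4}$ times. Avoiding this would require maintaining $\Theta$, $\Gamma$ and $W$ under low-rank updates. The second is the large power of $\kappa$ in Lemma~\ref{lem:long}, which is the reason that $c$ is tiny.

For tensors whose slices have bounded norm, the calculation behind \eqref{eq:sketch} gives relative error $\epsilon$ at cost only $U^{3/2}/\epsilon$. This leaves room for a much more efficient inner solver. Whether SOS optimization and the Max-Cut relaxation can be solved in matrix multiplication time remains open.

\end{document}
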